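\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\SetKwFor{Rep}{repeat}{times}{end}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\leak}{\mathrm{leak}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mD}{\mathbf{D}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mN}{\mathbf{N}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mT}{\mathbf{T}}
\newcommand{\mPi}{\mathbf{\Pi}}
\newcommand{\cA}{\mathcal{A}}
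\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\title{Spectral Clustering with Optimal Error\\ in Nearly-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guarantees for spectral clustering are usually stated in terms of the ratio $\Upsilon=\lambda_{k+1}/\rho(k)$ between the $(k+1)$-th Laplacian eigenvalue and the $k$-way expansion of a graph.
Existing guarantees need clusters of similar size, or lose a factor that grows with $k$, or lose a square root.
We give an algorithm which, whenever $\Upsilon$ exceeds an absolute constant, recovers \emph{every} cluster up to an $O(1/\Upsilon)$ fraction of its own volume.
The clusters may have arbitrary sizes, the total running time is nearly linear for all $k$ and $\lambda_{k+1}$, and the error is optimal up to a constant factor.
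We also show that a constant eigengap is enough for clusters to exist.
If $\lambda_{k+1}/\lambda_k$ exceeds an absolute constant, then in nearly-linear time we find $k$ disjoint sets of conductance $O(\lambda_k/\sqrt{\lambda_{k+1}})$, with no dependence on $k$.
\end{abstract}

\section{Introduction}
Dividing a graph into $k$ well-separated clusters is a basic task in data analysis, and spectral methods are a standard tool for it.
Their analysis compares the output with a partition $S_1,\dots,S_k$ attaining the $k$-way expansion $\rho(k)$, and the error depends on the gap $\Upsilon=\lambda_{k+1}/\rho(k)$~\cite{PSZ}.

Macgregor~\cite{Mac} showed that the $k$ eigenvectors of the classical algorithm can be replaced by $O(\epsilon^{-2}\log k)$ vectors from the power method.
For a graph with $n$ vertices and $m$ edges, the main theorem of~\cite{Mac} assumes that $\lambda_{k+1}=\Omega(1)$, that $\rho(k)=O(\epsilon/\log(n/\epsilon))$, and that all clusters have about the same volume.
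It bounds the \emph{total} misclassified volume by $O(\epsilon\cdot\vol(V))$.
The running time is $\Ot(m/\epsilon^2)$ plus the time $T_{\mathrm{KM}}$ of a constant-factor $k$-means approximation.

We replace all three assumptions by the single condition $\Upsilon\ge C$, for an absolute constant $C$.
Given only the graph and $k$, our algorithm takes $\Ot(m)$ time in total and returns a partition with
\[
 \vol(A_i\sd S_i)=O(1/\Upsilon)\cdot\vol(S_i)\qquad\text{for every } i .
\]
No algorithm can improve this bound by more than a constant factor.
To our knowledge it was not previously known to be achievable even in polynomial time.
With one further step, the algorithm also finds $k$ disjoint sets of low conductance when only the ratio $\lambda_{k+1}/\lambda_k$ is assumed to be a large constant.

\subsection{Sketch of Our Approach}
The $k$-means objective is a sum over the clusters, so it can be small even when some clusters are lost entirely.
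A natural remedy is to project away the clusters found so far and try again.
The difficulty is that the errors of successive rounds may add up.

We prevent this with a nonlinear form of the power method, which alternates between a random-walk operator and a random threshold.
We show that each cluster has a fixed \emph{core}, holding all but an $O(1/\Upsilon)$ fraction of its volume.
Starting from any vertex set, $O(\log n)$ steps of the iteration produce a set that contains each core entirely or not at all.
We can therefore cut the graph many times without damaging a core.
The algorithm keeps a family of disjoint sets and repeats the following steps.
\begin{enumerate}
 \item Compute random vectors in the part of the bottom eigenspace that the current sets do not account for.
 \item Round their level sets with the thresholded power method, and split the current sets accordingly.
 \item Remove the vertices which are only weakly attached to their own set.
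\end{enumerate}
Each round halves the number of missing sets.
After $\lceil\log_2k\rceil$ rounds every set holds exactly one core, and no call to $k$-means is needed.
Theorem~\ref{thm:main} states the guarantee.

\subsection{Related Work}
Table~\ref{tab:compare} lists the closest recovery guarantees.
The nearly-linear time algorithm of Peng, Sun and Zanetti~\cite{PSZ} needs a gap polynomial in $k$.
Macgregor and Sun~\cite{MS} need only a constant gap, but they assume balanced clusters and bound only the total error.
Sinop~\cite{Sinop} recovers every cluster under a constant gap with no balance assumption, starting from $k$ eigenvectors.
We improve that error from $O(\Upsilon^{-1/2})$ to $O(\Upsilon^{-1})$, and we compute no eigenvectors.

\begin{table}[t]
\centering\small
\caption{Recovery guarantees. The result of~\cite{Sinop} is stated there with cardinalities in place of volumes.}
\label{tab:compare}
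\medskip
\begin{tabular}{lllll}
\toprule
 & Gap assumption & Sizes & Relative error & Time\\
\midrule
\cite{PSZ} & $\Upsilon\ge\mathrm{poly}(k,\log n)$ & any & $\Ot(\mathrm{poly}(k)/\Upsilon)$, each cluster & $\Ot(m)$\\
\cite{Sinop} & $\Upsilon\ge C$ & any & $O(\Upsilon^{-1/2})$, each cluster & polynomial\\
\cite{MS} & $\Upsilon\ge C$ & balanced & $O(1/\Upsilon)$, total & polynomial\\
\cite{Mac} & $\Upsilon=\Omega(\epsilon^{-1}\log(n/\epsilon))$ & balanced & $O(\epsilon)$, total & $\Ot(m/\epsilon^2)+T_{\mathrm{KM}}$\\
 & and $\lambda_{k+1}=\Omega(1)$ & & & \\
Here & $\Upsilon\ge C$ & any & $O(1/\Upsilon)$, each cluster & $\Ot(m)$\\
\bottomrule
\end{tabular}
\end{table}

Gluch et al.~\cite{GKLMS} study regular graphs whose clusters have comparable sizes, inner conductance $\varphi$ and outer conductance $\epsilon$.
They set the goal of error $O(\epsilon)$ on every cluster, and they obtain $O(\epsilon\log k/\varphi^3)$ with a sublinear-time oracle.
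These graphs have $\lambda_{k+1}\ge\varphi^2/2$, so our error is $O(\epsilon/\varphi^2)$, although our algorithm reads the whole graph.

A second line of work seeks $k$ disjoint sets of low conductance.
Lee, Oveis Gharan and Trevisan~\cite{LOT} obtain conductance $O(k^2\sqrt{\lambda_k})$, and a recent preprint of Li~\cite{Li} gives the sharp general bound $O(\sqrt{\lambda_k\log(k+1)})$.
Kwok et al.~\cite{KLLOT} obtain $\mathrm{poly}(k)\,\lambda_k/\sqrt{\lambda_{k+1}}$.
Theorem~\ref{thm:gap} removes the dependence on $k$ under a constant eigengap.
Sun, Zhang and Zhou~\cite{SZZ} boost a given $\alpha$-approximate solution to a $(1+\epsilon)$-approximate one using $O(k(1+\log\alpha))$ minimum cuts, assuming a gap between consecutive expansion constants.
Theorem~\ref{thm:apx} assumes a spectral gap instead, needs no initial solution, and has no factor of $k$ in its running time.

Several of our ingredients have precedents.
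Filtered random vectors are used in~\cite{Mac,TPGV}, and projecting away the clusters already found is used in~\cite{GKLMS,Li,Sinop}.
Alternating diffusion with thresholding goes back to Merriman, Bence and Osher~\cite{MBO}, and breaking ties with a shared random threshold to Rabin~\cite{Rabin}.
Alon and Kahale~\cite{AK} analyse local correction on a core of a random graph.
Our existence proof adapts the argument of Kun~\cite{Kun}, which combines minimal sparse sets with smoothing; see also~\cite{OT}.
The cut improvement step follows the idea of Andersen and Lang~\cite{AL}.

\section{Preliminaries}
Let $G=(V,E,w)$ be an undirected graph with no isolated vertices, and let $1\le k<n$.
We write $d(u)$ for the weighted degree, $\vol(S)=\sum_{u\in S}d(u)$, $\overline S=V\setminus S$, and $\partial(S)=w(S,\overline S)$.
The weights are scaled to be at least $1$, so every nonempty set has volume at least $1$.
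Put $W=\vol(V)\ge n$.
The notation $O(\cdot)$ hides absolute constants.
The notation $\Ot(\cdot)$ also hides powers of $\log W$, which is $O(\log n)$ for polynomially bounded weights.
Running times count arithmetic operations.

We use the inner product $\ip xy=\sum_u d(u)x(u)y(u)$, and norms, adjoints and projections refer to it.
Thus $\norm{\one_S}^2=\vol(S)$, and Chebyshev's inequality reads $\vol\{u:|x(u)|\ge a\}\le\norm x^2/a^2$.
A \emph{standard Gaussian} $g$ has independent entries $g(u)\sim\mathrm N(0,1/d(u))$.
It satisfies $\E\ip gx\ip gy=\ip xy$ and $\E\norm{\mM g}^2\le\mathrm{rank}(\mM)\norm{\mM}^2$.

A \emph{family} $\cA$ is a collection of disjoint nonempty vertex sets, and $\mQ_\cA$ is the projection onto the span of their indicator vectors.
It averages a vector over each set, and can be applied in $O(n)$ time.
Orthogonal projections of equal rank satisfy $\norm{\mP_1-\mP_2}=\norm{(\mI-\mP_1)\mP_2}$.
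In particular, if $\cA=\{A_i\}$ and $\cK=\{K_i\}$ are families with $K_i\subseteq A_i$ for all $i$, then
\begin{equation}\label{eq:nested}
 \norm{\mQ_\cA-\mQ_\cK}^2=\max_i\frac{\vol(A_i\setminus K_i)}{\vol(A_i)} .
\end{equation}

We fix the parameters
\[
 \delta=10^{-4},\qquad \eta_0=\delta^3/16,\qquad l=\Theta(\log W),
\]
where $l$ is odd and its hidden constant is sufficiently large.
An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $(lW)^{O(1)}e^{-\Omega(l)}$.
We use $(lW)^{O(1)}$ such events, so they hold together with probability at least $1-1/(2n)$.

\subsection{Conductance and the Graph Spectrum}
The conductance of a nonempty set is $\Phi(S)=\partial(S)/\vol(S)$.
The $k$-way expansion $\rho(k)$ is the minimum of $\max_i\Phi(S_i)$ over partitions of $V$ into $k$ nonempty sets.
Let $\mathbf A$ and $\mD$ be the adjacency and degree matrices, and let $\mN=\mI-\mD^{-1}\mathbf A$.
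This operator is self-adjoint, and its eigenvalues $0=\lambda_1\le\dots\le\lambda_n\le2$ are those of the normalised Laplacian.
Its quadratic form is
\[
 \cE(x)=\ip x{\mN x}=\sum_{\{u,v\}}w(u,v)(x(u)-x(v))^2 .
\]
Let $\mP$ be the projection onto its first $k$ eigenvectors.
We abbreviate $\lambda=\lambda_{k+1}$ and assume throughout that $\lambda>0$.
The standard diameter bound~\cite{Chung} then gives $\lambda\ge W^{-2}$.
We use Cheeger's inequality in the following form.

\begin{lemma}[Cheeger's inequality, see~\cite{Chung}]\label{lem:cheeger}
Let $\omega$ be symmetric nonnegative weights with $\sum_v\omega(u,v)\le d(u)$ for all $u$.
Write $\cE_{\omega,S}(x)=\sum_{\{u,v\}\subseteq S}\omega(u,v)(x(u)-x(v))^2$.
\begin{enumerate}
\item[(a)] The support of any nonzero $x\ge0$ contains a nonempty set $Y$ with $\omega(Y,\overline Y)/\vol(Y)\le\sqrt{2\cE_{\omega,V}(x)}/\norm x$.
\item[(b)] Suppose $\omega(X,S\setminus X)\ge a\,\vol(X)$ for all $X\subseteq S$ with $\vol(X)\le\vol(S)/2$, where $a>0$.
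Then $\cE_{\omega,S}(x)\ge(a^2/2)\norm{x\one_S}^2$ whenever $\ip x{\one_S}=0$.
\end{enumerate}
\end{lemma}

\subsection{The PageRank Operator}
For $\theta>0$, let
\[
 \mT_\theta=(\mI+\mN/\theta)^{-1}=\frac{\theta}{1+\theta}\sum_{t\ge0}(1+\theta)^{-t}(\mD^{-1}\mathbf A)^t .
\]
This is the transition matrix of a random walk of expected length $1/\theta$.
It is self-adjoint, has nonnegative entries, fixes $\one_V$, and has eigenvalues $\theta/(\theta+\lambda_j)$.
Put $\omega(u,v)=d(u)\mT_\lambda(u,v)$, and define
\[
 \cH(x)=\ip x{(\mI-\mT_\lambda)x}=\cE_{\omega,V}(x),\qquad \leak(S)=\cH(\one_S)=\omega(S,\overline S).
\]
Comparing eigenvalues gives, for every $x$ and every $\theta\le\lambda$,
\begin{equation}\label{eq:forms}
 \tfrac12\norm{(\mI-\mP)x}^2\le\cH(x)\le\min\{\norm x^2,\ \cE(x)/\lambda\},
 \qquad \ip x{(\mI-\mT_\theta)x}\le\frac\lambda\theta\,\cH(x).
\end{equation}
Call a family \emph{$\eta$-tight} if $\leak(S)\le\eta\,\vol(S)$ for each member $S$.
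By~\eqref{eq:forms} we have $\leak(S)\le\partial(S)/\lambda$, so a partition attaining $\rho(k)$ is $(1/\Upsilon)$-tight.

\begin{lemma}\label{lem:tight}
If $\cS$ is $\eta$-tight, then $\cH(x)\le2\eta\norm x^2$ on the range of $\mQ_\cS$.
If also $|\cS|=k$, then $\lambda_k\le4\eta\lambda$ and $\norm{\mP-\mQ_\cS}^2\le4\eta$.
\end{lemma}
\begin{proof}
For $x=\sum_ia_i\one_{S_i}$, the inequality $(a-a')^2\le2a^2+2a'^2$ gives $\cH(x)\le2\sum_ia_i^2\,\leak(S_i)\le2\eta\norm x^2$.
If $|\cS|=k$, the Courant--Fischer theorem gives $\lambda_k/(2\lambda)\le\lambda_k/(\lambda_k+\lambda)\le2\eta$, and~\eqref{eq:forms} gives $\norm{(\mI-\mP)\mQ_\cS}^2\le4\eta$.
\end{proof}

\subsection{Laplacian Solvers}\label{sec:solver}
Let $\mathbf B$ be a positive definite, symmetric, diagonally dominant matrix with $O(m)$ nonzero entries.
The solver of Spielman and Teng~\cite{ST} approximates $\mathbf B^{-1}c$ to relative error $\epsilon$ in the norm $(y^\intercal\mathbf By)^{1/2}$.
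It takes time $m\log^{O(1)}(n/p)\log(1/\epsilon)$ and fails with probability at most $p$.

Take $\mathbf B=(1+\theta)\mD-\mathbf A$ with $W^{-O(1)}\le\theta\le1$.
Then $\mT_\theta x=\theta\mathbf B^{-1}\mD x$ and $\theta\norm y^2\le y^\intercal\mathbf By\le3\norm y^2$.
So in $\Ot(m)$ time we can w.h.p.\ compute $\mT_\theta x$ with error at most $100^{-l}\norm x$.
At an additive cost in the failure probability, we analyse the algorithm with a solver that always meets this bound and whose errors are otherwise arbitrary.
We need two consequences.
\begin{enumerate}
\item[(E1)] If $|x(u)|\le1$ for all $u$, then each entry of $\mT_\theta x$ is computed to within $100^{-l}\sqrt W\le0.01$.
\item[(E2)] Let $\mM=\mT_\theta-\mQ_\cA$, and let $q$ be a polynomial of degree at most $l$ whose coefficients have absolute sum at most $3^l$.
Then $q(\mM)g$ is computed to within $8^{-l}\norm g$ using $l$ solves.
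Indeed $\norm\mM\le1$, so each power $\mM^jg$ has error at most $((1+100^{-l})^j-1)\norm g\le2l\cdot100^{-l}\norm g$.
\end{enumerate}

\section{Algorithm Description and Analysis}\label{sec:analysis}
We first describe the cores and two procedures that preserve them.
We then assemble the algorithm and prove the main theorem.
The lemmas of this section are proved in Appendix~\ref{app:analysis}.

\subsection{Rounding with the Thresholded Power Method}\label{sec:cores}
Fix an $\eta_0$-tight family $\cS=\{S_1,\dots,S_k\}$, which need not cover $V$, and a number $\mu\in(\lambda/16,\lambda]$.
The algorithm will find such a $\mu$ by itself.
Set
\[
 \mT=\mT_{\delta\mu}\qquad\text{and}\qquad b_i=16\,\leak(S_i)/\delta\le\delta^2\vol(S_i).
\]
A walk started at a typical vertex of $S_i$ ends in $S_i$, but some vertices are exceptions.
We remove these, then remove the vertices whose walks often end at a removed vertex, and so on.
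The next lemma shows that little is lost.

\begin{lemma}\label{lem:core}
There is a family $\cK$ of sets $K_i\subseteq S_i$, called the \emph{cores}, such that for every $i\le k$:
\begin{enumerate}
\item[(a)] $(\mT\one_{K_i})(u)\ge0.9$ for all $u\in K_i$;
\item[(b)] $\vol(S_i\setminus K_i)\le40b_i$ and $\langle\one_{\overline{K_i}},\mT\one_{K_i}\rangle\le41b_i$;
\item[(c)] $\norm{\mP-\mQ_\cK}\le8\delta$ and $\norm{\mT-\mQ_\cK}\le9\delta$.
\end{enumerate}
\end{lemma}

The cores appear only in the analysis and do not depend on any random choice.
By (a), the rest of the graph has little influence on a core vertex.
By (c), a minority inside a core shrinks geometrically under thresholding.
Algorithm~\ref{alg:consensus} chooses its threshold at random so that no core stays evenly divided.

\begin{algorithm}[htb]
\caption{\textsc{Consensus}$(\mT,X)$}\label{alg:consensus}
\Rep{$2l$}{
 Choose $\tau\in\{1/3,2/3\}$ uniformly at random\;
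 $X\gets\{u:(\mT\one_X)(u)>\tau\}$\;
}
\Return $X$\;
\end{algorithm}

\begin{lemma}\label{lem:consensus}
Let $X\subseteq V$ and let $X'$ be the output of \textsc{Consensus}$(\mT,X)$.
W.h.p., each core is contained in $X'$ or disjoint from it.
If $\vol(X\cap K_i)\ge0.8\,\vol(K_i)$ then $K_i\subseteq X'$, and if $\vol(X\cap K_i)\le0.2\,\vol(K_i)$ then $K_i\cap X'=\emptyset$.
\end{lemma}

A set holding a small core may also hold many stray vertices from large clusters.
Algorithm~\ref{alg:trim} removes them.
Its random signs estimate $(\mT\one_A)(u)$ for all $A\in\cA$ and $u\in A$ at once.

\begin{algorithm}[htb]
\caption{\textsc{Trim}$(\mT,\cA)$}\label{alg:trim}
\Rep{$l$}{
 Draw vectors $s_1,\dots,s_l$ of the form $\sum_{A\in\cA}\pm\one_A$, with all signs independent and uniform\;
 Delete from its set every vertex $u$ with $\frac1l\sum_{j}s_j(u)\,(\mT s_j)(u)<0.7$\;
}
\Return the nonempty sets of $\cA$\;
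\end{algorithm}

A family \emph{respects the cores} if each core lies inside one of its members.
For a member $A$, let $K_A$ be the union of the cores inside $A$, and let $b_A=\sum_{K_i\subseteq A}b_i$.
The family is \emph{clean} if it respects the cores and $\vol(A\setminus K_A)\le84b_A$ for every member $A$.
Every member of a clean family contains a core, so there are at most $k$ members.
Lemma~\ref{lem:core}(b) gives $84b_A\le84\delta^2\vol(K_A)/(1-40\delta^2)\le100\delta^2\vol(A)$.
Hence, by~\eqref{eq:nested}, a clean family satisfies
\begin{equation}\label{eq:clean}
 \norm{\mQ_\cA-\mQ_{\{K_A\,:\,A\in\cA\}}}\le10\delta .
\end{equation}

\begin{lemma}\label{lem:trim}
If $\cA$ respects the cores, then w.h.p.\ \textsc{Trim}$(\mT,\cA)$ deletes no core vertex and returns a clean family.
\end{lemma}

\subsection{The Clustering Algorithm}
Algorithm~\ref{alg:main} combines these procedures.
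It filters random vectors through the polynomial
\[
 q(s)=\sum_{j>l/2}\binom lj s^j(1-s)^{l-j},
\]
which approximates a step at $1/2$.
Its outer loop searches for the scale of $\lambda_{k+1}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds.
Suppose $\lambda_{k+1}\ge C\rho(k)$, and let $\{S_i\}_{i=1}^k$ be a partition attaining $\rho(k)$.
Given $G$ and $k$, Algorithm~\ref{alg:main} followed by the completion step of Lemma~\ref{lem:complete} runs in $\Ot(m)$ time.
With probability at least $1-1/n$ it returns a partition $\{A_i\}_{i=1}^k$ such that, after relabelling,
\[
 \vol(A_i\sd S_i)\le C\cdot\frac{\rho(k)}{\lambda_{k+1}}\cdot\vol(S_i)\qquad\text{for every } i\le k .
\]
\end{theorem}

We deduce this from a more general statement.
It allows vertices that belong to no cluster, and it charges each cluster only for its own boundary.

\begin{theorem}\label{thm:general}
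Let $\{S_i\}_{i=1}^k$ be an $\eta_0$-tight family; for example, any family with $\max_i\Phi(S_i)\le\eta_0\lambda_{k+1}$.
Algorithm~\ref{alg:main} runs in $\Ot(m)$ time.
W.h.p.\ it returns a number $\mu\in(\lambda_{k+1}/16,\lambda_{k+1}]$ and a family $\{A_i\}_{i=1}^k$ such that, after relabelling,
\[
 \vol(A_i\sd S_i)\le C_1\,\leak(S_i)\le C_1\,\partial(S_i)/\lambda_{k+1}\qquad\text{for every } i\le k,
\]
where $C_1=2000/\delta$.
\end{theorem}

\begin{algorithm}[t]
\caption{\textsc{CoreCluster}$(G,k)$}\label{alg:main}
\For{$\mu=1,\frac12,\frac14,\dots$ \textnormal{with} $\mu\ge W^{-2}/16$}{
 $\mT\gets\mT_{\delta\mu}$ and $\cA\gets\textsc{Trim}(\mT,\{V\})$\;
 \Rep{$\lceil\log_2k\rceil$}{
  \For{$t\in\{1,\dots,l\}$}{
   $y_t\gets q(\mT-\mQ_\cA)\,g_t$ for a fresh standard Gaussian $g_t$\;
   $X_{t,h}\gets\textsc{Consensus}(\mT,\{u:y_t(u)>h\})$ for each $h\in\{2^{-1},\dots,2^{-l}\}$\;
  }
  Split each member of $\cA$ into classes of vertices that lie in the same sets $X_{t,h}$\label{line:split}\;
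  $\cA\gets\textsc{Trim}(\mT,\cA)$\;
 }
 Draw a fresh standard Gaussian $g$\;
 \If{$|\cA|=k$ \textnormal{and} $\norm{(\mT_\mu-\mQ_\cA)^lg}\le4^{-l}\norm g$}{\Return $\cA$ and $\mu$\;}
}
\end{algorithm}

\begin{remark}
The hypotheses of~\cite[Theorem~3.1]{Mac} imply those of Theorem~\ref{thm:main} for large $n$.
The total error is then $O(\epsilon\,\vol(V)/\log(n/\epsilon))$ in place of $O(\epsilon\,\vol(V))$.
The running time loses both the factor $\epsilon^{-2}$ and the term $T_{\mathrm{KM}}$.
\end{remark}

\begin{remark}
The error in Theorem~\ref{thm:main} is optimal up to the constant, because the optimal partition need not be determined more accurately.
This holds for every $k\ge2$ and at every scale of $\lambda_{k+1}$ and $\Upsilon$, as the next lemma shows.
\end{remark}

\begin{lemma}\label{lem:lower}
For all $k\ge2$ and $\alpha\ge\beta\ge1$, there is a graph with $\rho(k)=\Theta(1/\alpha)$ and $\lambda_{k+1}=\Theta(1/\beta)$ which has two partitions attaining $\rho(k)$ with the following property.
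For every $A\subseteq V$, one of the two partitions has $\vol(A\sd S)\ge\vol(S)/(4\Upsilon)$ for all of its members $S$.
\end{lemma}

We now turn to the proofs of the theorems.
Suppose that $\cA$ is clean and has $k-r$ members.
Then $\mT-\mQ_\cA$ is close to a projection of rank $r$.
The total noise in a filtered vector is therefore proportional to $r$, and it can spoil only $r/2$ of the cores.

\begin{lemma}\label{lem:split}
In the setting of Section~\ref{sec:cores}, suppose a round of Algorithm~\ref{alg:main} starts with a clean family of $k-r$ sets.
W.h.p., the family produced by line~\ref{line:split} respects the cores, and at least $k-r/2$ of its members contain a core.
\end{lemma}

The last two lemmas concern the stopping test and the vertices that end up in no set.
A similar completion step is mentioned in~\cite{Sinop}.

\begin{lemma}\label{lem:test}
Let $\cA$ be any family of $k$ sets.
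If $\mu>\lambda$, then w.h.p.\ the stopping test of Algorithm~\ref{alg:main} rejects.
If $\norm{\mT_\mu-\mQ_\cA}\le1/8$, then it accepts.
\end{lemma}

\begin{lemma}\label{lem:complete}
Let $\{A_i\}_{i=1}^k$ be a family and let $U=V\setminus\bigcup_iA_i$.
Suppose $U$ is a disjoint union of possibly empty sets $U_i$ with $\vol(U_i)\le\beta^*\vol(A_i)$.
Without knowing $\beta^*$ or the $U_i$, we can in $\Ot(n)$ time divide $U$ into sets $U_i'$ with $\vol(U_i')\le4\beta^*\vol(A_i)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider an iteration of the outer loop with $\mu\in(\lambda/16,\lambda]$.
By Lemma~\ref{lem:trim}, the initial family is clean and has one member.
By Lemmas~\ref{lem:split} and~\ref{lem:trim}, each round ends with a clean family and at least halves $k-|\cA|$.
After $\lceil\log_2k\rceil$ rounds we have $k-|\cA|<1$.
So $\cA$ has $k$ members, each containing exactly one core.
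Label them so that $K_i\subseteq A_i$.
Then
\[
 \vol(A_i\sd S_i)\le\vol(A_i\setminus K_i)+\vol(S_i\setminus K_i)\le124b_i\le C_1\leak(S_i).
\]

It remains to show that the algorithm stops at such an iteration.
By Lemma~\ref{lem:test}, it does not stop while $\mu>\lambda$.
Since $W^{-2}\le\lambda\le2$, the loop includes a value $\mu\in(\lambda/16,\lambda/8]$.
If this value is reached, Lemma~\ref{lem:tight} gives $\norm{\mT_\mu-\mP}\le\max\{\lambda_k/\mu,\ \mu/(\mu+\lambda)\}\le1/9$.
Lemma~\ref{lem:core}(c) and~\eqref{eq:clean} give $\norm{\mP-\mQ_\cA}\le18\delta$.
Hence $\norm{\mT_\mu-\mQ_\cA}\le1/8$, and the test accepts.

There are $O(\log W)$ values of $\mu$, each with $O(\log W)$ rounds.
A round uses $O(l^3)$ solves and $O(nl^3)$ further operations.
The total time is therefore $\Ot(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C\ge1/\eta_0$, so that the partition is $\eta_0$-tight.
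Theorem~\ref{thm:general} gives a family with $\vol(A_i\sd S_i)\le\kappa\,\vol(S_i)$, where $\kappa=C_1\rho(k)/\lambda\le1/2$.
The sets $U_i=U\cap S_i$ cover $U=V\setminus\bigcup_iA_i$, and $\vol(U_i)\le\kappa\,\vol(S_i)\le2\kappa\,\vol(A_i)$.
Lemma~\ref{lem:complete} extends the family to a partition, adding volume at most $8\kappa\,\vol(A_i)\le12\kappa\,\vol(S_i)$ to $A_i$.
The final error is at most $13\kappa\,\vol(S_i)$, and $13C_1\le C$.
\end{proof}

\section{Clustering from an Eigengap}\label{sec:gap}
So far we have assumed that clusters exist.
In practice $k$ is often chosen by looking for a jump in the spectrum, and we now show that a constant-factor jump is sufficient.
Since $\lambda_k\le2\rho(k)$~\cite{LOT}, this assumption is weaker than that of Theorem~\ref{thm:main}, up to the value of the constant.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that the following holds whenever $\lambda_{k+1}\ge C\lambda_k$.
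Given $G$ and $k$, in $\Ot(m)$ time and with probability at least $1-1/n$, we can find a family $\cB=\{B_i\}_{i=1}^k$ with
\[
 \max_i\Phi(B_i)=O\!\left(\frac{\lambda_k}{\sqrt{\lambda_{k+1}}}\right)
 \qquad\text{and}\qquad
 \norm{\mP-\mQ_\cB}^2=O\!\left(\frac{\lambda_k}{\lambda_{k+1}}\right).
\]
\end{theorem}

When the conductances are small compared with $\lambda_{k+1}$, we can match them almost exactly.

\begin{theorem}\label{thm:apx}
There is an absolute constant $C$ such that the following holds.
Let $0<\epsilon<1$, and let $\{S_i\}_{i=1}^k$ be a family with $\max_i\Phi(S_i)\le\epsilon^2\lambda_{k+1}/C$.
Given $G$, $k$ and $\epsilon$, in $\Ot(m\cdot\mathrm{poly}(1/\epsilon))$ time and with probability at least $1-1/n$, we can find a family $\{B_i\}_{i=1}^k$ such that, after relabelling, $\Phi(B_i)\le(1+\epsilon)\Phi(S_i)$ for every $i$.
\end{theorem}

\begin{remark}
The sets in these two theorems are disjoint but need not cover $V$, as is usual for higher-order Cheeger inequalities.
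\end{remark}

The proof of Theorem~\ref{thm:gap} rests on two existence statements, which are proved in Appendix~\ref{app:gap}.
Write $\gamma=\lambda_k/\lambda_{k+1}$.

\begin{lemma}\label{lem:exist}
If $\gamma\le2^{-25}\eta_0^2$, then there is an $\eta_0$-tight family of $k$ sets.
\end{lemma}

\begin{lemma}\label{lem:polish}
If there is an $\eta_0$-tight family of $k$ sets, then there is an $O(\gamma)$-tight family of $k$ sets, each of conductance $O(\lambda_k/\sqrt\lambda)$.
\end{lemma}

To pass from small misclassified volume to small conductance, we use the following result of Li, Nanongkai, Panigrahi and Saranurak.

\begin{lemma}[Approximate isolating cuts, \cite{LNPS}]\label{lem:iso}
Given a weighted undirected graph with $m$ edges, a set of terminals and $0<\epsilon<1$, a randomised algorithm running in $\Ot(m\cdot\mathrm{poly}(1/\epsilon))$ time finds, with high probability, pairwise disjoint sets $V_t$, one for each terminal $t$.
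The set $V_t$ contains $t$ and no other terminal, and its cut weight is within a factor $1+\epsilon$ of the minimum over all such sets.
\end{lemma}

We apply it as follows.
Given a family $\{A_i\}_{i=1}^k$ and $\beta>0$, let $A_0=V\setminus\bigcup_{i\ge1}A_i$.
Add terminals $t_0,\dots,t_k$ to $G$, and join each $u\in A_i$ to $t_i$ by an edge of weight $\beta d(u)$.
For $X\subseteq V$, the cut weight of $\{t_i\}\cup X$ is $\partial(X)+\beta\,\vol(X\sd A_i)$.
Lemma~\ref{lem:iso} therefore yields disjoint sets $B_1,\dots,B_k\subseteq V$ with
\begin{equation}\label{eq:iso}
 \partial(B_i)+\beta\,\vol(B_i\sd A_i)\le(1+\epsilon)\bigl(\partial(X)+\beta\,\vol(X\sd A_i)\bigr)\qquad\text{for all }X\subseteq V .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For large $C$, Lemmas~\ref{lem:exist} and~\ref{lem:polish} give an $O(\gamma)$-tight family $\{S_i\}$ with $\Phi(S_i)=O(\lambda_k/\sqrt\lambda)$, and this family is $\eta_0$-tight.
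By Theorem~\ref{thm:general}, Algorithm~\ref{alg:main} returns $\mu=\Theta(\lambda)$ and sets with $\vol(A_i\sd S_i)=O(\gamma)\vol(S_i)$.
Use~\eqref{eq:iso} with $\beta=\sqrt\mu$, $\epsilon=1/2$ and $X=S_i$.
This gives
\[
 \partial(B_i)+\sqrt\mu\,\vol(B_i\sd A_i)=O(\lambda_k/\sqrt\lambda)\,\vol(S_i).
\]
Hence $\vol(B_i\sd S_i)=O(\gamma)\vol(S_i)\le\vol(S_i)/2$, and the conductance bound follows.
Also $\leak(B_i)\le\leak(S_i)+\vol(B_i\sd S_i)$, so $\cB$ is $O(\gamma)$-tight.
Lemma~\ref{lem:tight} now bounds $\norm{\mP-\mQ_\cB}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
Theorem~\ref{thm:general} gives $\vol(A_i\sd S_i)\le C_1\partial(S_i)/\lambda$ and $\mu\in(\lambda/16,\lambda]$.
Use~\eqref{eq:iso} with $\beta=\epsilon\mu/(10C_1)$, accuracy $\epsilon/10$ and $X=S_i$.
This gives
\[
 \partial(B_i)+\beta\,\vol(B_i\sd A_i)\le(1+\epsilon/10)^2\,\partial(S_i).
\]
Hence $\vol(B_i\sd S_i)=O(\partial(S_i)/(\epsilon\lambda))\le(\epsilon/10)\vol(S_i)$ for large $C$.
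Therefore $\Phi(B_i)\le(1+\epsilon/10)^2(1-\epsilon/10)^{-1}\Phi(S_i)\le(1+\epsilon)\Phi(S_i)$.
\end{proof}

\section{Conclusion}
A constant ratio $\lambda_{k+1}/\rho(k)$ is enough to recover every cluster with optimal error in nearly-linear time, whatever the number and sizes of the clusters.
A constant ratio $\lambda_{k+1}/\lambda_k$ is enough to find $k$ disjoint sets of low conductance, with no loss depending on $k$.

These results are theoretical, and we report no experiments.
Our constants are very large and the algorithm uses $O(\log^5W)$ Laplacian solves, so we do not claim that it outperforms the method of~\cite{Mac} in practice.
Reducing these overheads is a natural next step, as is obtaining the same error with a sublinear-time oracle.

\appendix

\section{Omitted detail from Section~\ref{sec:analysis}}\label{app:analysis}
We begin by constructing the cores.

\begin{proof}[Proof of Lemma~\ref{lem:core}]
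Lemma~\ref{lem:tight} gives $\norm{\mP-\mQ_\cS}\le\delta$ and $\lambda_k\le\delta^3\lambda/4$.
Hence
\[
 \norm{\mT-\mP}\le\max\left\{\frac{\lambda_k}{\delta\mu},\frac{\delta\mu}{\lambda}\right\}\le\delta
 \qquad\text{and}\qquad\norm{\mT-\mQ_\cS}\le2\delta .
\]
Fix $i$ and write $S=S_i$.
Since $\mT\one_V=\one_V$, the last inequality in~\eqref{eq:forms} gives
\begin{equation}\label{eq:escape}
 \ip{\one_S}{\mT\one_{\overline S}}=\ip{\one_S}{(\mI-\mT)\one_S}\le b_i .
\end{equation}
Let $Z_0=\emptyset$ and $Z_{t+1}=\{u\in S:(\mT\one_{\overline S\cup Z_t})(u)>0.1\}$.
These sets increase with $t$, because $\mT$ has nonnegative entries.

We show by induction that $\vol(Z_t)\le40b_i$.
A vertex $u\in Z_{t+1}$ has $(\mT\one_{\overline S})(u)>1/20$ or $(\mT\one_{Z_t})(u)>1/20$.
By~\eqref{eq:escape}, the vertices of the first kind have volume at most $20b_i$.
On $S$ we have $\mQ_\cS\one_{Z_t}=\vol(Z_t)/\vol(S)\le40\delta^2\le1/40$.
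So a vertex of the second kind has $((\mT-\mQ_\cS)\one_{Z_t})(u)>1/40$.
By Chebyshev's inequality, these vertices have volume at most $(80\delta)^2\vol(Z_t)\le20b_i$.
This completes the induction.

The sequence stabilises at a set $Z$.
Let $K_i=S\setminus Z$, which is nonempty because $40b_i<\vol(S)$.
Property (a) holds because $Z$ is a fixed point of the recursion.
For (b), we have $\langle\one_{\overline{K_i}},\mT\one_{K_i}\rangle\le\ip{\one_{\overline S}}{\mT\one_S}+\vol(Z)\le41b_i$.
Finally,~\eqref{eq:nested} gives $\norm{\mQ_\cS-\mQ_\cK}\le\sqrt{40}\,\delta\le7\delta$, which implies (c).
\end{proof}

Next we analyse the two procedures.

\begin{proof}[Proof of Lemma~\ref{lem:consensus}]
Fix a core $K$ and one iteration, with current set $X$ and threshold $\tau$.
Let $a=\vol(X\cap K)/\vol(K)$, and let $a'$ be the same ratio after the iteration.
We claim that
\begin{equation}\label{eq:contract}
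 a\le\tau-0.12\ \Longrightarrow\ a'\le\frac a{100},
 \qquad\qquad
 a\ge\tau+0.12\ \Longrightarrow\ 1-a'\le\frac{1-a}{100}.
\end{equation}
Suppose $a\le\tau-0.12$, and let $u\in K$ belong to the new set.
By (E1), $(\mT\one_X)(u)\ge\tau-0.01$.
By Lemma~\ref{lem:core}(a), $(\mT\one_{X\cap K})(u)\ge\tau-0.11\ge a+0.01$.
On the other hand, $\mQ_\cK\one_{X\cap K}$ equals $a$ on $K$.
By Lemma~\ref{lem:core}(c) and Chebyshev's inequality, such vertices have volume at most $(900\delta)^2\vol(X\cap K)\le\vol(X\cap K)/100$.
This proves the first implication.
The second follows from the same argument applied to $\overline X$ and $1-\tau$, since $\mT\one_{\overline X}=\one_V-\mT\one_X$.

Call $K$ \emph{decided} if $a\le0.2$ or $a\ge0.8$.
For a decided core,~\eqref{eq:contract} applies with either threshold.
So the volume of its minority shrinks by a factor of $100$ in every later iteration.
After $l$ iterations this volume is less than $1$, and the minority is empty.
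This proves the last sentence of the lemma.

If $a\le1/2$ then the choice $\tau=2/3$ makes $K$ decided, and if $a>1/2$ then $\tau=1/3$ does.
So $K$ is decided after the first $l$ iterations, except with probability $2^{-l}$.
A union bound over the cores finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trim}]
Let $u$ lie in a current set $A$.
The variables $s_j(u)(\mT s_j)(u)$ are independent, lie in $[-1,1]$, and have mean $(\mT\one_A)(u)$.
By Hoeffding's inequality and (E1), w.h.p.\ every computed average is within $0.11$ of its mean.
By Lemma~\ref{lem:core}(a) and induction, no core vertex is then deleted.
Moreover, every vertex that survives an iteration has $(\mT\one_A)(u)\ge1/2$.

Fix a member $A$, and write it as $K_A\cup J_t$ after $t$ iterations, where $J_t$ meets no core.
Then $\mQ_\cK\one_{J_t}=0$ and $J_{t+1}\subseteq J_t$.
Parts (b) and (c) of Lemma~\ref{lem:core} give
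\[
 \tfrac12\vol(J_{t+1})\le\ip{\one_{J_{t+1}}}{\mT\one_{K_A}}+\ip{\one_{J_{t+1}}}{(\mT-\mQ_\cK)\one_{J_t}}\le41b_A+9\delta\,\vol(J_t).
\]
Iterating, $\vol(J_l)\le83b_A+(18\delta)^lW\le83b_A+0.01$.
Either $J_l$ is empty or $\vol(J_l)\ge1$.
In both cases $0.99\,\vol(J_l)\le83b_A$, and so $\vol(J_l)\le84b_A$.
\end{proof}

We now show that each round makes progress.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
By Lemma~\ref{lem:consensus}, w.h.p.\ no set $X_{t,h}$ cuts a core.
So the new family respects the cores.

\emph{The filter.}
Let $\mM=\mT-\mQ_\cA$ and $\mR=\mQ_\cK-\mQ_{\{K_A:A\in\cA\}}$.
The operator $\mR$ is a projection of rank $r$.
By Lemma~\ref{lem:core}(c) and~\eqref{eq:clean}, $\norm{\mM-\mR}\le19\delta$.
By Weyl's inequality, $r$ eigenvalues of $\mM$ are within $19\delta$ of $1$, and the others are within $19\delta$ of $0$.
Let $\mPi$ project onto the eigenvectors of the first kind.
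Then $\norm{\mPi-\mR}\le38\delta$, and $\mPi-\mR$ has rank at most $2r$.

Since $l$ is odd, $q(s)+q(1-s)=1$.
For $|s|\le1/20$ we have $|q(s)|\le2^l|s(1-s)|^{l/2}\le2^{-l}$.
Hence $\norm{q(\mM)-\mPi}\le2^{-l}$.
The coefficients of $q$ have absolute sum at most $\sum_j\binom lj2^{l-j}=3^l$.
By (E2), the vector $y$ computed from a Gaussian $g$ satisfies $\norm{y-\mPi g}\le2^{1-l}\norm g$.
In particular, $\E\norm{y-\mPi g}^2\le4^{1-l}n\le\delta^2$.

\emph{Good cores.}
Let $e_i=\E\norm{\one_{K_i}\cdot(\mPi-\mR)g}^2$, where the product with $\one_{K_i}$ is entrywise.
Then $\sum_ie_i\le2r(38\delta)^2$.
Call $K_i$ \emph{good} if $e_i\le(76\delta)^2$.
At most $r/2$ cores are not good.
Writing $z=\mR g$, every good core satisfies
\begin{equation}\label{eq:good}
 \E\norm{\one_{K_i}\cdot(y-z)}^2\le(77\delta)^2 .
\end{equation}
It suffices to show that w.h.p.\ any two good cores in the same member $A$ are separated.

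\emph{Separating two good cores.}
Let $K_i,K_j\subseteq A$ be distinct good cores with volumes $v_i\le v_j$, and let $v=\vol(K_A)\ge2v_i$.
The vector $z$ is constant on $K_i$, with value $z_i=\ip g{\one_{K_i}/v_i-\one_{K_A}/v}$, and similarly on $K_j$.
So $(z_i,z_j)$ is a centred Gaussian pair with
\[
 \mathrm{Var}(z_i)=\frac1{v_i}-\frac1v\ge\frac1{2v_i},\qquad\mathrm{Cov}(z_i,z_j)=-\frac1v<0 .
\]
One of the thresholds $h$ satisfies $1/(12\sqrt{v_i})<h\le1/(6\sqrt{v_i})$.
Then $2h$ is at most half the standard deviation of $z_i$, so $\Pr[z_i\ge2h]\ge0.3$.
Given any positive value of $z_i$, the variable $z_j$ is a possibly degenerate Gaussian with negative mean.
Hence $\Pr[z_i\ge2h\text{ and }z_j\le0]\ge0.15$.

By~\eqref{eq:good} and Markov's inequality, each of the bounds
\[
 \norm{\one_{K_i}\cdot(y-z)}^2\le h^2v_i/5,\qquad\norm{\one_{K_j}\cdot(y-z)}^2\le h^2v_i/5
\]
fails with probability at most $720(77\delta)^2<0.05$.
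So with probability at least $0.05$, both bounds hold, $z_i\ge2h$, and $z_j\le0$.
In that case, by Chebyshev's inequality, the set $\{u:y(u)>h\}$ contains at least $0.8$ of the volume of $K_i$ and at most $0.2$ of the volume of $K_j$.
By Lemma~\ref{lem:consensus}, \textsc{Consensus} then separates $K_i$ from $K_j$.

This holds for each of the $l$ fresh Gaussians, whatever happened for the earlier ones.
The pair therefore stays together with probability at most $0.95^l$.
A union bound over the pairs completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Let $\mM=\mT_\mu-\mQ_\cA$.
By (E2), $\mM^lg$ is computed to within $8^{-l}\norm g$.
If $\norm\mM\le1/8$, the computed norm is at most $2\cdot8^{-l}\norm g\le4^{-l}\norm g$, and the test accepts.

Now suppose $\mu>\lambda$.
The span of the first $k+1$ eigenvectors of $\mN$ contains a unit vector $x$ with $\mQ_\cA x=0$.
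So $\ip x{\mM x}\ge\mu/(\mu+\lambda)>1/2$, and $\mM$ has a unit eigenvector $f$ with eigenvalue above $1/2$.
Then $\norm{\mM^lg}\ge2^{-l}|\ip fg|$, and acceptance implies $|\ip fg|\le2^{1-l}\norm g$.
This has probability at most
\[
 \Pr\bigl[\norm g^2>2^l\bigr]+\Pr\bigl[|\ip fg|\le2^{1-l/2}\bigr]\le n2^{-l}+2^{1-l/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
We may assume $U\ne\emptyset$, so that $\beta^*\ge1/W$.
Order the sets so that $a_i=\vol(A_i)$ is non-increasing, and order $U$ by non-increasing degree.
Given a guess $\beta$, for $i=1,\dots,k$ put the next unassigned vertices into $U_i'$ until $\vol(U_i')\ge\beta a_i$ or none remain.
Accept the guess if all of $U$ is assigned and $\vol(U_i')\le2\beta a_i$ for all $i$.

We claim that every $\beta\ge\beta^*$ is accepted.
All of $U$ is assigned, because $\vol(U)\le\beta\sum_ia_i$.
Suppose $U_i'$ receives a vertex $u$ with $d(u)>\beta a_i$.
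Then $u$ and all its predecessors are too heavy to lie in any of $U_i,\dots,U_k$, so they lie in $U_1\cup\dots\cup U_{i-1}$.
By construction their total volume exceeds $\beta\sum_{j<i}a_j$, which is a contradiction.
So every vertex of $U_i'$ has degree at most $\beta a_i$, and $\vol(U_i')\le2\beta a_i$.

Try $\beta=1/W,2/W,4/W,\dots$ in turn.
The first accepted guess is at most $2\beta^*$.
Any $\beta\ge W$ is accepted, so there are $O(\log W)$ guesses.
\end{proof}

We end with the lower bound.

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Take a cycle on the $4k$ vertices $u_i,u_i',v_i,v_i'$, with indices modulo $k$ and weights
\[
 w(u_i,u_i')=\alpha,\qquad w(u_i',v_i)=1,\qquad w(v_i,v_i')=\beta,\qquad w(v_i',u_{i+1})=1 .
\]
Let $S_i=\{u_i,u_i',v_i,v_i'\}$ and $S_i'=\{v_{i-1},v_{i-1}',u_i,u_i'\}$.
Each of these sets has volume $s=2(\alpha+\beta+2)$ and boundary $2$.
In any $k$-way partition, every part has boundary at least $2$ and some part has volume at most $s$.
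So $\rho(k)=2/s$, and both partitions attain it.

Let $x$ vanish on $u_1,\dots,u_k$, and let $E_i$ be the contribution to $\cE(x)$ of the four edges displayed above.
Then $x(u_i')^2\le E_i/\alpha$, $x(v_i')^2\le E_i$ and $x(v_i)^2\le2E_i$.
Hence $\norm x^2\le(2+3(\beta+1))\cE(x)\le4(\beta+1)\cE(x)$.
These vectors form a subspace of codimension $k$, so $\lambda_{k+1}\ge1/(4(\beta+1))$.
The $2k$ pairs $\{u_i,u_i'\}$ and $\{v_i,v_i'\}$ show that $\lambda_{k+1}\le\lambda_{2k}\le2\rho(2k)\le2/(\beta+1)$.

For all $i$ and $j$ we have $\vol(S_i\sd S_j')\ge4(\beta+1)\ge1/\lambda_{k+1}=s/(2\Upsilon)$.
By the triangle inequality, no set is at distance less than $s/(4\Upsilon)$ from a member of each partition.
\end{proof}

\section{Omitted detail from Section~\ref{sec:gap}}\label{app:gap}
We construct the tight family one set at a time.
Each new set is an expander for the weights $\omega$, and this keeps the constants from deteriorating as more sets are removed.

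\begin{proof}[Proof of Lemma~\ref{lem:exist}]
Let $0\le j<k$.
Suppose we have an $\eta_0$-tight family $S_1,\dots,S_j$ in which every member $S$ satisfies
\begin{equation}\label{eq:poincare}
 \norm{x\one_S}^2\le2^{17}\,\cE_{\omega,S}(x)\qquad\text{whenever }\ip x{\one_S}=0 .
\end{equation}
We will find one more such set inside $U=V\setminus\bigcup_{i\le j}S_i$.
Let $\nu_1\le\nu_2\le\cdots$ be the eigenvalues of the form $\cH$ restricted to vectors supported on $U$.
We call the corresponding eigenvectors \emph{local}.

\emph{Step 1: $|U|\ge k-j$ and $\nu_{k-j}\le2^{20}\gamma$.}
Consider the vectors $x$ in the range of $\mP$ that are orthogonal to $\one_{S_1},\dots,\one_{S_j}$.
They form a space of dimension at least $k-j$, and they satisfy $\cH(x)\le\gamma\norm x^2$ by~\eqref{eq:forms}.
Summing~\eqref{eq:poincare} over the disjoint sets $S_i$ gives
\[
 \norm{x\one_{\overline U}}^2\le2^{17}\cH(x)\le2^{17}\gamma\norm x^2\le\tfrac12\norm x^2 .
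\]
So the map $x\mapsto x\one_U$ is injective on this space.
By~\eqref{eq:forms},
\[
 \cH(x\one_U)\le2\cH(x)+2\norm{x\one_{\overline U}}^2\le2^{19}\gamma\norm x^2\le2^{20}\gamma\norm{x\one_U}^2 .
\]
The claim follows from the Courant--Fischer theorem.

\emph{Step 2: $\nu_{k-j+1}\ge1/4$, if this eigenvalue exists.}
Suppose not.
Let $x$ be in the span of $\one_{S_1},\dots,\one_{S_j}$, and let $y$ be in the span of the first $k-j+1$ local eigenvectors.
These vectors have disjoint supports.
If $x+y\ne0$, Lemma~\ref{lem:tight} gives
\[
 \cH(x+y)\le4\eta_0\norm x^2+2\nu_{k-j+1}\norm y^2<\tfrac12\norm{x+y}^2 .
\]
The sums $x+y$ form a space of dimension $k+1$, which contains a nonzero vector in the kernel of $\mP$.
This contradicts~\eqref{eq:forms}.

\emph{Step 3: improving a set.}
Let $X\subseteq U$ be nonempty with $\leak(X)\le\vol(X)/64$.
We claim that there is a nonempty $Y\subseteq U$ with $\vol(Y)\le\frac54\vol(X)$ and $\leak(Y)\le\eta_0\vol(Y)$.
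Let $f$ be the projection of $\one_X$ onto the first $k-j$ local eigenvectors.
Steps 1 and 2 give
\[
 \cH(f)\le2^{20}\gamma\,\vol(X),\qquad\norm{f-\one_X}^2\le4\,\leak(X)\le\vol(X)/16 .
\]
Let $x=\max\{f-\frac12,0\}$, taken entrywise.
Its support lies in $U$ and has volume at most $\vol(X)+4\norm{f-\one_X}^2\le\frac54\vol(X)$.
The map $s\mapsto\max\{s-\frac12,0\}$ is $1$-Lipschitz, so $\cH(x)\le\cH(f)$ and $\norm{x-\frac12\one_X}\le\norm{f-\one_X}$.
Thus $\norm x^2\ge\vol(X)/16$ and $\cH(x)\le2^{24}\gamma\norm x^2$.
Lemma~\ref{lem:cheeger}(a) gives a nonempty $Y$ in the support of $x$ with $\leak(Y)/\vol(Y)\le\sqrt{2^{25}\gamma}\le\eta_0$.

\emph{Step 4: the next set.}
Apply Lemma~\ref{lem:cheeger}(a) to the absolute value of the first local eigenvector.
By Step 1, this gives a nonempty $S\subseteq U$ with $\leak(S)\le\eta_0\vol(S)$.
Among all such sets, choose $S$ of minimum volume.

Let $X\subset S$ be nonempty with $\vol(X)\le\vol(S)/2$.
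Then $\leak(X)>\vol(X)/64$, since otherwise Step 3 would contradict the minimality of $S$.
Minimality also gives $\leak(S\setminus X)>\eta_0\vol(S\setminus X)$.
Therefore
\[
 2\,\omega(X,S\setminus X)=\leak(X)+\leak(S\setminus X)-\leak(S)\ge\left(\tfrac1{64}-\eta_0\right)\vol(X)\ge\tfrac1{128}\vol(X).
\]
Lemma~\ref{lem:cheeger}(b) with $a=1/256$ shows that $S$ satisfies~\eqref{eq:poincare}.
Taking $S_{j+1}=S$ completes the induction.
\end{proof}

Finally, we smooth the cores with a continuous version of the thresholded power method.

\begin{proof}[Proof of Lemma~\ref{lem:polish}]
Apply Lemma~\ref{lem:core} with $\mu=\lambda$, and let $v_i=\vol(K_i)$.
Let $\psi(s)=\min\{1,\max\{0,3s-\frac32\}\}$.
This function is $3$-Lipschitz, vanishes for $s\le1/2$, and equals $1$ for $s\ge5/6$.
Start from $x_i=\one_{K_i}$, and repeatedly replace every $x_i$ by $\psi(\mT x_i)$, with $\psi$ applied entrywise.
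We claim that the following properties are preserved:
\begin{equation}\label{eq:inv}
 0\le x_i\le1,\qquad x_i=1\text{ on }K_i,\qquad x_ix_j=0\text{ for }i\ne j,\qquad\norm{x_i}\le2\sqrt{v_i}.
\end{equation}
The first is immediate, and the second follows from Lemma~\ref{lem:core}(a).
For the third, $\sum_ix_i\le1$ implies $\sum_i\mT x_i\le1$, so at each vertex at most one $\mT x_i$ exceeds $1/2$.
For the fourth, the second and third properties give $\mQ_\cK x_i=\one_{K_i}=\psi(\one_{K_i})$.
Hence
\[
 \norm{\psi(\mT x_i)-\one_{K_i}}\le3\norm{(\mT-\mQ_\cK)x_i}\le54\delta\sqrt{v_i}\le\sqrt{v_i}.
\]

The eigenvalues of $\mT$ are at most $1$, and they are at most $\delta$ on the kernel of $\mP$.
Therefore
\[
 \cE(\psi(\mT x_i))\le9\,\cE(\mT x_i)\le9\lambda_k\norm{x_i}^2+9\delta^2\cE(x_i)\le36\lambda_kv_i+\tfrac1{10}\cE(x_i).
\]
The conditions~\eqref{eq:inv} define a compact set.
So the iteration has a limit point $(x_1,\dots,x_k)$ that satisfies~\eqref{eq:inv} and has $\cE(x_i)\le40\lambda_kv_i$ for all $i$.

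Fix $i$, write $x=x_i$, and let $y=\min\{x,1-x\}$.
The vector $y$ vanishes on every core, so $\norm{\mP y}\le8\delta\norm y$ by Lemma~\ref{lem:core}(c).
It follows that
\begin{equation}\label{eq:band}
 \tfrac\lambda2\norm y^2\le\lambda\norm{(\mI-\mP)y}^2\le\cE(y)\le\cE(x).
\end{equation}

Choose $s\in[1/4,3/4]$ uniformly at random, and let $X=\{u:x(u)>s\}$.
Consider an edge $\{u,v\}$, and put $t=|x(u)-x(v)|$.
The edge is cut with probability at most $2t$.
It can be cut only if $x(u)$ is within $t$ of $[1/4,3/4]$, in which case $4(y(u)+t)\ge1$.
So it is cut with probability at most $8t(y(u)+t)$.
We sum over the edges, and use the Cauchy--Schwarz inequality,~\eqref{eq:band} and $\lambda\le2$ to get
\[
 \E\,\partial(X)\le8\left(\sqrt{\cE(x)}\,\norm y+\cE(x)\right)=O\!\left(\cE(x)/\sqrt\lambda\right)=O\!\left(\lambda_kv_i/\sqrt\lambda\right).
\]
Fix a value of $s$ for which $\partial(X)$ is at most its expectation.
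Since $|\one_X-x|\le3y$ entrywise,~\eqref{eq:forms} and~\eqref{eq:band} give
\[
 \leak(X)\le2\cH(x)+18\norm y^2\le38\,\cE(x)/\lambda=O(\gamma v_i).
\]
The set $X$ contains $K_i$, so $\vol(X)\ge v_i$.
It lies in the support of $x_i$, so the sets obtained for different $i$ are disjoint.
They form the required family.
\end{proof}

\end{document}
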